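\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\bp}{\mathbf p}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{A fluctuation-induced first order transition for the
three-dimensional Ohta-Kawasaki energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

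\begin{document}
\maketitle

\begin{abstract}
We study the order-disorder transition of the diffuse interface
Ohta-Kawasaki energy in three dimensions at a small temperature $T>0$,
in the macroscopic limit and at nearly symmetric composition. At
symmetric composition the minimizers of the energy order continuously.
Brazovskii predicted in 1975 that thermal fluctuations make such a
transition discontinuous. We prove that his self-consistent free
energy is asymptotically exact as $T\to0$. The limit has a first order
transition from a disordered to a locally lamellar state, displaced by
an explicit multiple of $T^{2/3}$. In the presence of an arbitrarily
weak periodic field, which selects the position of the lamellae, we
prove more: the infinite volume free energy fails to be differentiable
at every fixed, sufficiently small $T>0$. The proof uses neither
reflection positivity nor a cluster expansion.
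\end{abstract}

\tableofcontents

\section{Introduction and main results}

The energy introduced by Ohta and Kawasaki \cite{OK} for diblock
copolymer melts is the basic model of pattern formation by a
short-range attraction competing with Coulomb repulsion. A central
question about it is how a macroscopic sample passes from the uniform
state to a patterned one. This paper treats that question at positive
temperature.

Let $\TT=\R^3/L\Z^3$ with $L\in2\pi\mathbb N$. For $u$ with mean
$\bar u$ we consider
\begin{multline}\label{OK}
\mathcal E(u)=\int_\TT\Big(\frac12|\nabla u|^2+U(u)-\frac\chi2u^2
+\frac12(u-\bar u)(-\Delta)^{-1}(u-\bar u)\Big)dx\\
+\int_\TT\Big(\frac\beta2|(\Delta+1)(u-\bar u)|^2-Hu\cos x_1\Big)dx .
\end{multline}
For $U(u)=u^4/4$ the first line is, after rescaling, the energy studied
in \cite{KMN}, with interface width $\varepsilon=1/\chi$. We make two
regularizations. We fix an arbitrary $\beta>0$, so that the Gibbs
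measure proportional to $e^{-\mathcal E/T}$ exists without
renormalization. We also take $U(u)=u^4/4$ for $|u|\le2$ only, and
continue it as a $C^2$ function with $U''=12$. The Coulomb term is not
modified. The number $H\ge0$ is the strength of an external field.

At zero temperature and $H=0$ much is known. For large $\chi$,
Kn\"upfer, Muratov and Novaga \cite{KMN} located the onset of
non-trivial minimizers in terms of the optimal binding energy of
Gamow's model, which has since been determined by Chodosh and Gianocca
\cite{CG}. The dilute limit of the sharp interface model is analyzed to
the next order in \cite{FLS}, and Reggiani \cite{Reg} proved that
lamellae minimize the sharp interface energy at symmetric composition.
The order-disorder line ends at the critical point $\chi=2$, $\bar u=0$
\cite{CPW}. When this point is crossed at $\bar u=0$, the amplitude of
the minimizers grows continuously from zero.

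Experiments on nearly symmetric melts show a discontinuous transition
instead \cite{Bates}. The accepted explanation is due to Brazovskii
\cite{Br}, and was adapted to copolymers by Fredrickson and Helfand
\cite{FH}. The modes that lose stability fill a whole sphere in Fourier
space, and their thermal fluctuations are strong enough to change the
order of the transition, however small $T$ is. The argument in
\cite{Br,FH} resums a class of diagrams and compares a few trial
phases. We are not aware of a previous proof of this prediction.

The relevant scaling is
\begin{equation}\label{scaling}
\eta=T^{1/3},\qquad u=\bar u+\eta\varphi,\qquad
2-\chi+3\bar u^2=t\eta^2,\qquad \bar u=g\eta,\qquad H=h\eta^3 .
\end{equation}
Let $f_{\eta,L}(t,g,h)$ be the free energy per unit volume in units of
$\eta^4$, normalized as in \eqref{f} below, and put
\[
\alpha=\frac1{4\pi\sqrt{1+\beta}} .
\]
By a \emph{wave field} we mean a random pair $(v,\theta)$, where $v$ is
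a real solution of $\Delta v+v=0$ in $\R^3$ with $\E v(0)^4<\infty$ and
$\theta\in\R/2\pi\Z$, whose law is invariant under all the maps
$(v,\theta)\mapsto(v(\cdot+x),\theta+x_1)$. The zero temperature
Landau energy is
\begin{equation}\label{Landau}
\mathcal L(a,g,h)=\inf_{(v,\theta)}
\E\Big[\frac a2v(0)^2+gv(0)^3+\frac14v(0)^4-hv(0)\cos\theta\Big].
\end{equation}

\begin{theorem}\label{t:limit}
As $\eta\to0$ and $\eta L\to\infty$, locally uniformly in $(t,g,h)$,
\begin{equation}\label{F}
f_{\eta,L}(t,g,h)\to F(t,g,h):=\min_{m>0}\Big\{\frac{\alpha^2}{2m}
+\frac t2m+\frac34m^2+\mathcal L(t+3m,g,h)\Big\}.
\end{equation}
\end{theorem}

In particular, one may let $L\to\infty$ first. The number $m$ is the
variance of the fluctuations. No assumption is made on the structure of
the competing states. For small asymmetry the limit can be computed.
Set
\begin{equation}\label{tc}
t_c=-\big(9+6\sqrt3\big)^{1/2}\Big(\frac{3\sqrt3-5}2\Big)^{1/3}
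(3\alpha)^{2/3}\approx-2.031\,(3\alpha)^{2/3}.
\end{equation}
For $t>t_c$ let $r(t)$ solve $r-3\alpha/\sqrt r=t$. For $t<t_c$ let
$r(t)$ be the larger solution of $r+3\alpha/\sqrt r=-t$. We write
$\gamma_r$ for the Gaussian measure of mass $r$ defined in
Sec.~\ref{s:gibbs}. As $\eta\to0$, its covariance converges to
$\alpha r^{-1/2}\sin|x|/|x|$.

\begin{theorem}\label{t:braz}
There is $g_0>0$ such that for $h=0$, $|g|\le g_0$ and $t\ne t_c$ the
following holds under the Gibbs measure, as $\eta\to0$ and
$\eta L\to\infty$.
\begin{enumerate}[(i)]
\item $\E\fint_\TT\varphi^2\to\frac13(r(t)-t)$. At $t_c$ this function
has a jump of size $\approx0.286\,(3\alpha)^{2/3}$.
\item On a suitable probability space there are independent random
fields $v$ and $\Phi$, with $\Phi$ of law $\gamma_{r(t)}$, such that
$\E\fint_\TT|\varphi-v-\Phi|^2\to0$.
\item Seen from a uniformly chosen point, $v$ converges in law to zero
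if $t>t_c$. If $t<t_c$, every limit in law is a plane wave
$A\cos(n\cdot x+\theta')$, with $A^2=\frac43r(t)$, a random unit vector
$n$ and a random phase $\theta'$.
\end{enumerate}
\end{theorem}

Thus the transition takes place at
$\chi\approx2+3\bar u^2+2.031\,(3\alpha T)^{2/3}$, it is discontinuous,
and it leads directly to lamellae in a whole interval of compositions.
These are the predictions of \cite{Br,FH}, with the same numerical
constant.

A discontinuity that appears in a limit, as in the theorem of Lebowitz
and Penrose \cite{LP}, could still be rounded for every $T>0$. Our last
result excludes this when an arbitrarily weak field is present.

\begin{theorem}\label{t:true}
Let $g=0$. There is $h_0>0$ such that for each $h\in(0,h_0]$ there are
numbers $t_c(h)$ and $M_1<M_2$ with the following property. Given
$\vartheta>0$, fix any sufficiently small $\eta>0$, and let $f_\eta$ be
the limit of $f_{\eta,L}(\cdot,0,h)$ on $\{|t-t_c(h)|<1\}$ along some
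sequence $L\to\infty$. Then there is $t^*$ with
$|t^*-t_c(h)|\le\vartheta$ and
\[
2f_\eta'(t^*-)\ge M_2-\vartheta,\qquad 2f_\eta'(t^*+)\le M_1+\vartheta .
\]
As $h\to0$, we have $t_c(h)\to t_c$, and $M_2-M_1$ tends to the jump in
Theorem \ref{t:braz}(i).
\end{theorem}

Such limits $f_\eta$ exist, because the functions $f_{\eta,L}$ are
concave in $t$ and locally bounded. The transition in Theorem
\ref{t:true} is entirely due to fluctuations: for $h>0$ the Landau
energy $\mathcal L(\cdot,0,h)$ is real analytic, by \eqref{Lh} below.
We do not prove non-differentiability at fixed $T$ for $h=0$, since our
argument joins pieces of the ordered phase and needs them to have a
common orientation. We also make no claim about long-range order or
about the periodicity of minimizers.

The main step in the proof of Theorem \ref{t:limit} is a conditional
central limit theorem. We show that under \emph{any} law of bounded free
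energy density, a few very noisy observations of the field make its
value at a typical point Gaussian, with a slowly varying variance. The
observations carry negligible information, so they do not change the
free energy. Decompositions of this type are used in mean field theory
\cite{CD,Eld,EM}, and perturbation by a large Gaussian appears in
\cite{Lat}. Here they are combined with Stein's characterization of the
normal law and with the curvature of the sphere of critical modes.

For Theorem \ref{t:true}, the error in \eqref{F} is of the order of the
volume, so it hides the cost of a sparse interface. The usual remedies
are reflection positivity \cite{KS,BC} or a convergent expansion of
each phase \cite{LMP}. We use neither. Instead, we cover the torus by
independent random translates of the region occupied by one phase, as
in Matheron's dead leaves model \cite{Mat}. This compares the free
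energy of that region with the exact, unknown, bulk free energy, up to
a small multiple of the area of its boundary. Cutting and joining
random fields is made possible by the stochastic control formula for
the entropy \cite{BD,Leh}, whose use in field theory goes back to
\cite{BG}.

The paper is arranged as follows. Sec.~\ref{s:setting} introduces the
measures and energies that we use, and solves the limit problem. In
Sec.~\ref{s:limit} we prove the central limit theorem and deduce
Theorems \ref{t:limit} and \ref{t:braz}. In Sec.~\ref{s:true} we prove a
Peierls bound, Theorem \ref{t:peierls}, from which Theorem \ref{t:true}
follows.

\section{Setting}\label{s:setting}

Unless stated otherwise, limits and the symbol $o(1)$ refer to an
arbitrary sequence along which $\eta\to0$, $\eta L\to\infty$ and
$(t,g,h)$ converges. All other data may vary along the sequence, so the
estimates are uniform in them. The constants $c,C>0$ are independent of
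$\eta$ and $L$. Integrals with no domain are over $\TT$, and $\|\cdot\|$
is the norm of $L^2(\TT)$.

We divide $\TT$ by a rectangular grid into \emph{cells}, with vertices
in $2\pi\Z^3$ and sides between $1/\eta$ and $3/\eta$. Each cell is
divided into \emph{boxes} with sides comparable to $\eta^{-1/2}$. For a
union of cells $S$, we let $S_d$ be the union of the cells at most $d$
steps from $S$, a step leading to any touching cell. A \emph{cutoff} is
a smooth function $0\le\psi\le1$ with $|\nabla^k\psi|\le C_k\eta^k$.

\subsection{The Gibbs measure}\label{s:gibbs}

On functions of mean zero define
\[
\cD=\eta^{-1}(\Delta+1),\qquad
\Omega=\cD\big((-\Delta)^{-1}+\beta\big)\cD .
\]
By \eqref{scaling}, up to a constant,
$\mathcal E/T=\eta\int(\frac12\varphi\,\Omega\varphi+V(\varphi))$. Here,
with $U_\eta(z)=\eta^{-4}U(\eta z)$,
\[
V(\varphi)=U_\eta(g+\varphi)-U_\eta(g)-U_\eta'(g)\varphi
+\tfrac12(t-3g^2)\varphi^2-h\varphi\cos x_1 .
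\]
For $|\varphi|\le1/\eta$ this equals
$\frac t2\varphi^2+g\varphi^3+\frac14\varphi^4-h\varphi\cos x_1$. The
function $U_\eta(z)$ is comparable to $z^2\min(z^2,\eta^{-2})$. Hence,
for $r$ in a bounded set and $\eta$ small,
\begin{equation}\label{growth}
c\big(\varphi^2+U_\eta(\varphi)\big)-C\le
V(\varphi)-\tfrac12r\varphi^2\le C(1+\varphi^4).
\end{equation}

A \emph{mass} is a measurable function $r$ on $\TT$ with values in an
interval $[r_-,r_+]\subset(0,\infty)$, which contains $1$ and is fixed
in Sec.~\ref{s:limitF}. Let $\gamma_r$ be the centered Gaussian measure
on continuous functions of mean zero with covariance
$\eta^{-1}(\Omega+r)^{-1}$. Put
\[
\sigma[r]=\alpha|\TT|+\frac1{2\eta}
\Tr\big(\log(\Omega+r)-\log(\Omega+1)\big).
\]
The symbol of $\Omega$ at $|k|=1+\eta p$ tends to $4(1+\beta)p^2$. For
constant $r$, convergence of Riemann sums therefore gives, uniformly in
$r$,
\begin{equation}\label{sigma}
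\int\varphi(x)^2d\gamma_r\to
\frac1{2\pi^2}\int_\R\frac{dp}{r+4(1+\beta)p^2}=\frac\alpha{\sqrt r},
\qquad \sigma_\eta(r):=\frac{\sigma[r]}{|\TT|}\to\alpha\sqrt r .
\end{equation}
The Gibbs measure and the free energy are
\begin{equation}\label{f}
d\mu=\frac1{\mathcal Z}\,e^{-\eta\int(V(\varphi)-\varphi^2/2)}\,d\gamma_1,
\qquad f=f_{\eta,L}=\alpha-\frac{\log\mathcal Z}{\eta|\TT|}.
\end{equation}

For a law $\nu$ with mean $\bar v$, and with $\Ent$ denoting relative
entropy, set
\begin{align}
\cF(\nu)&=\sigma[r]+\frac1\eta\Ent(\nu|\gamma_r)
+\E_\nu\int\Big(V(\varphi)-\frac r2\varphi^2\Big)\label{cF}\\
&=\sigma[r]+\frac1\eta\Ent(\nu|\bar v+\gamma_r)
+\frac12\int\bar v\,\Omega\bar v
+\E_\nu\int\Big(V(\varphi)-\frac r2(\varphi-\bar v)^2\Big).\label{cF2}
\end{align}
By the formulas for the relative densities of Gaussian measures, the two
lines agree and do not depend on the mass $r$. The Gibbs variational
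principle gives, for all laws $\nu$ and events $\cA$,
\begin{equation}\label{gibbs}
\cF(\nu)\ge f|\TT|,\qquad
\cF\big(\mu(\cdot|\cA)\big)=f|\TT|-\eta^{-1}\log\mu(\cA).
\end{equation}

\subsection{Gaussian fields and drifts}

A \emph{noise} is a cylindrical Brownian motion $(B_s)_{0\le s\le1}$ in
$L^2(\TT;\R^3\times\R\times\R)$ with respect to some filtration.
Writing $B_1=(B',B'',B''')$, the field
\[
\Phi_r=\Phi_r[B]=\eta^{-1/2}(\Omega+r)^{-1}
\big(\cD(-\Delta)^{-1}\dv B'+\sqrt\beta\,\cD B''+\sqrt r\,B'''\big)
\]
has law $\gamma_r$. Here $(\Omega+r)^{-1}$ is taken to vanish on
constants.

To make the Coulomb energy local, we regard a function $y$ as carrying
a vector field $\bp$ with $\dv\bp=\cD y$, and put
\[
q_r(y)=|\bp|^2+\beta|\cD y|^2+ry^2 .
\]
The minimum of $\int q_r(y)$ over $\bp$ is $\int y(\Omega+r)y$. Supports
and equalities refer to the pair $(y,\bp)$. Solutions of $\Delta y+y=0$
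carry $\bp=0$. A \emph{drift} is $Y=\int_0^1\dot Y_s\,ds$, where
$\dot Y$ is a progressively measurable, square integrable process of
such pairs. With $\varphi=\Phi_r+Y$, define
\begin{gather*}
\cJ_r(Y)=\sigma[r]+\int\E\Big[\frac12\int_0^1q_r(\dot Y_s)\,ds
+V(\varphi)-\frac r2\varphi^2\Big],\\
e[Y](x)=\E\Big[\int_0^1q_1(\dot Y_s)\,ds+U_\eta(Y)\Big](x).
\end{gather*}
Note that $\E Y^2\le e[Y]$.

\begin{lemma}\label{l:drift}
The law $\nu$ of $\Phi_r+Y$ satisfies $\cF(\nu)\le\cJ_r(Y)$. Every $\nu$
with bounded density with respect to $\gamma_r$ arises in this way, with
equality.
\end{lemma}

\begin{proof}
We use the standard entropy formula \cite{BD,Leh,BuD}. By Girsanov's
theorem, the law of $B+\int_0^\cdot b_s\,ds$ has entropy at most
$\frac12\E\int_0^1\|b_s\|^2ds$ relative to that of $B$. By martingale
representation, a law with bounded density is obtained in this way with
equality. Now the least value of $\|b\|^2$ subject to $\Phi_r[b]=y$ is
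$\eta\int y(\Omega+r)y$, and entropy decreases under the map $\Phi_r$.
This gives the inequality. For the equality, use the density
$(d\nu/d\gamma_r)(\Phi_r[B])$.
\end{proof}

\begin{lemma}\label{l:local}
Let $B,\tilde B$ be jointly Gaussian noises, $r$ a mass and $r_0$ a
constant mass. If $B=\tilde B$ and $r=r_0$ within distance $d/\eta$ of
$x$, then for every $n$
\[
\E\big|\Phi_r[B](x)-\Phi_{r_0}[\tilde B](x)\big|^2\le C_n(1+d)^{-n}.
\]
\end{lemma}

\begin{proof}
The symbol of $(\Omega+r_0)^{-1}$ is
$|k|^2/(\eta^{-2}(|k|^2-1)^2(1+\beta|k|^2)+r_0|k|^2)$. Hence the three
symbols $a$ that define $\eta^{1/2}\Phi_{r_0}$ are smooth, also at
$k=0$, and satisfy $\int_{\R^3}|\nabla^na|^2\le C_n\eta^{1-2n}$. By
Plancherel's theorem and periodization, their kernels have squared
$L^2$ norm at most $C_n\eta(1+d)^{-n}$ outside the ball of radius
$d/\eta$. This handles the change of noise. For the change of mass, use
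\[
\Phi_r-\Phi_{r_0}=(\Omega+r_0)^{-1}
\big((r_0-r)\Phi_r+\eta^{-1/2}(\sqrt r-\sqrt{r_0})B'''\big)
\]
and the fact that the covariance operator of $\Phi_r$ is at most
$C/\eta$.
\end{proof}

Multiplying a drift by a cutoff violates local neutrality. The next
lemma repairs this. It is the reason for taking $U''$ bounded.

\begin{lemma}\label{l:cut}
For each cutoff $\psi$ there is a linear map $\cC_\psi$ on pairs such
that $\cC_\psi y=\psi y$ outside $N^1$, where $N^k$ is the
$k$-neighborhood of $\operatorname{supp}\nabla\psi$, and
\[
\int_{N^1}e[\cC_\psi Y]\le C\int_{N^3}e[Y].
\]
It enlarges supports by a distance at most $1$.
\end{lemma}

\begin{proof}
Let $\varrho$ be a radial mollifier supported in the unit ball. There is
an integrable radial vector field $\kappa$, supported in the same ball,
with $\dv\kappa=\delta_0-(\Delta+1)\varrho$. Put
\[
w=-\nabla\psi\cdot\bp+\eta^{-1}(2\nabla\psi\cdot\nabla y+y\Delta\psi),
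\qquad
\cC_\psi(y,\bp)=(\psi y-\eta\,\varrho*w,\ \psi\bp+\kappa*w).
\]
Since $\cD(\psi y)=\dv(\psi\bp)+w$, this is an admissible pair. Interior
elliptic estimates give $\|w\|^2\le C\int_{N^3}q_1(y)$. Finally,
$U_\eta(\psi y-\eta\varrho*w)\le C(U_\eta(y)+|\varrho*w|^2)$.
\end{proof}

\subsection{The Landau energy}

Below, moments of a wave field are evaluated at the origin.

\begin{lemma}\label{l:waves}
For an ergodic wave field let $I=\E v^2>0$ and
$Q=\E v^4-\frac32I^2$. Then $Q\ge0$, with equality if and only if $v$ is
a plane wave of amplitude $\sqrt{2I}$. Moreover,
$|\E v^3|\le C_0Q/\sqrt I$ with a universal constant $C_0$.
\end{lemma}

\begin{proof}
Let $\nu(dp)$ be the spectral measure of $v^2$, and write
$s=|p|^2\in[0,4]$. By ergodicity $\nu(\{0\})=I^2$. Integration by parts
gives $\E|\nabla v^2|^2=\frac43\E v^4$, and so
\begin{equation}\label{Q}
Q=\frac38\int_{s>0}(4-s)\,d\nu .
\end{equation}
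Thus $v^2+|\nabla v|^2=\frac12(\Delta+4)v^2$ has mean $2I$ and variance
at most $CQ$. If $Q=0$, then on an open set $v=\sqrt{2I}\cos\omega$ with
$|\nabla\omega|=1$ and $\Delta\omega=0$. By Bochner's formula $\omega$
is affine, and by analyticity $v$ is a plane wave. The converse is
immediate.

For the last assertion let $w_y(x)=v(x+y)v(x-y)$. Integration by parts
gives
\[
2\E|\nabla w_y|^2=\int(4-s)\cos(2p\cdot y)\,d\nu\le2\E|\nabla v^2|^2.
\]
Since $(\Delta_x+\Delta_y)w=-4w$, the average of $w_y$ over a centered
Gaussian $y$ of covariance $\ell^2$ is $\bar w=e^{-\ell^2(4+\Delta)/2}v^2$.
Hence
\[
\E_y\E|\nabla(w_y-\bar w)|^2\le\int s\big(1-e^{-\ell^2(4-s)}\big)d\nu
\le C\ell^2Q .
\]
Let $P$ be the spectral projection onto $c\le s\le4-c$. Together with
\eqref{Q}, we obtain $\E_y\E|Pw_y|^2\le C\ell^2Q$ for all $\ell\ge1$.

Let $v_a,v_b$ be convolutions of $v$ with Schwartz functions whose
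Fourier transforms are supported near two small caps of the sphere.
Suppose that the lines through the centers of the caps make an angle of
at least $20^\circ$. Then $v_av_b$ is an integral of translates of
$Pw_y$ against a rapidly decaying weight. Using the last bound for
dyadic $\ell$ gives $\E|v_av_b|^2\le CQ$.

Split $v$ and $\nabla v$ into finitely many such pieces $v_e$, using
caps of diameter $1/100$. Only triples $v_av_bv_c$ with mutual angles
close to $120^\circ$ contribute to $\E v^3$. Suppose that
$|v_e|\ge c\sqrt I$ for some $e$. The cap $e$ is separated from $a$ or
from $b$, say from $a$, and
$|v_av_bv_c|\le CI^{-1/2}|v_av_e||v_bv_c|$. If there is no such $e$, then
$v^2+|\nabla v|^2<I$. This event has probability at most $CQ/I^2$, and
on it $|v_av_bv_c|\le CI^{3/2}$. Both cases contribute at most
$CQ/\sqrt I$.
\end{proof}

\begin{proposition}\label{p:landau}
There is $C_1$ such that $\mathcal L(a,g,0)=-\frac16\min(a,0)^2$ whenever
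$|a|>C_1g^2$. The only minimizers are $v=0$ for $a>0$, and plane waves of
amplitude $A^2=-\frac43a$ for $a<0$. Also,
\begin{equation}\label{Lh}
\mathcal L(a,0,h)=\min_{A\ge0}\Big(\frac a4A^2+\frac3{32}A^4-\frac h2A\Big).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to consider ergodic fields. The inequality
$gv^3+\frac14v^4\ge-g^2v^2$ settles the case $a>2g^2$. For $a<-C_1g^2$
with $C_1$ large, it also shows that fields with $I\le(8C_0g)^2$ have
energy greater than $-a^2/6$. All other fields have energy at least
$\frac a2I+\frac38I^2+\frac18Q$, by Lemma \ref{l:waves}. For \eqref{Lh},
put $A=\sqrt{2I}$ and use $Q\ge0$ together with
\begin{equation}\label{pin}
-\E[v\cos\theta]=-\frac A2+\frac1{2A}\E(v-A\cos\theta)^2 . \qedhere
\end{equation}
\end{proof}

\subsection{The limit free energy}\label{s:limitF}

Let $\Psi(m)$ be the expression minimized in \eqref{F}.

\begin{proposition}\label{p:F}
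Let $h=0$ and $|g|\le g_0$, with $g_0$ small. For $t\neq t_c$ the unique
minimizer of $\Psi$ is $m=\alpha/\sqrt{r(t)}$. It satisfies
$t+3m=r(t)$ for $t>t_c$ and $t+3m=-r(t)$ for $t<t_c$. Moreover,
$r(t)>C_1g^2$ and $2\partial_tF=\frac13(r(t)-t)$.
\end{proposition}

\begin{proof}
Let $g=0$, $a=t+3m$ and $r=\alpha^2/m^2$. The function $\Psi$ is $C^1$.
It is strictly convex where $a>0$, and $\Psi''=\alpha^2m^{-3}-\frac32$
where $a<0$. So there is one local minimum with $a=r$, and at most one
with $a=-r$, given by the larger root $r$. At these points
\[
12\Psi+t^2=6\alpha\sqrt r\pm r^2,\qquad
2\,d\Psi/dt=(r-t)/3,
\]
with the sign of $a$. The second minimum has smaller $m$, hence larger
$r$. The difference of the two values is therefore strictly monotone in
$t$. The second minimum is the higher one when it first appears, and the
lower one as $t\to-\infty$. So the values cross exactly once.

At the crossing, write the two values of $r$ as $(3\alpha)^{2/3}x^2$ and
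$(3\alpha)^{2/3}y^2$. Then
\[
(3\alpha)^{-2/3}t=x^2-1/x=-y^2-1/y,\qquad x^4+y^4=2(y-x).
\]
For $z=(x^2+y^2)/(xy)$ these equations give $z^2-2=2z$ and
$(xy)^3=(z-2)/z^2$. Thus $z=1+\sqrt3$, which yields \eqref{tc},
$x^2\approx0.2008$ and $y^2\approx1.0591$.

For $g\ne0$, Proposition \ref{p:landau} and the monotonicity of
$\mathcal L$ in $a$ show that $\Psi$ changes only where $|a|\le C_1g^2$,
and there by $O(g^4)$. In that range $12\Psi+t^2\ge-Cg^4$, so it contains
no minimizer when $-t$ is large. The range is empty for $t\ge1$. For the
remaining $t$ it contains no minimizer by compactness, if $g_0$ is
small.
\end{proof}

For $g=0$, by \eqref{Lh}, $F$ is the minimum of
\begin{equation}\label{Psi2}
\Psi(m,A)=\frac{\alpha^2}{2m}+\frac t2m+\frac34m^2+\frac{t+3m}4A^2
+\frac3{32}A^4-\frac h2A .
\end{equation}
At $h=0$, $t=t_c$ its two minimizers with $A\ge0$ are non-degenerate,
because $y^3>\frac12$. Their values have different derivatives in $t$.
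By the implicit function theorem, for $0<h\le h_0$ there is $t_c(h)$ near
$t_c$ at which \eqref{Psi2} has exactly two minimizers $(m_i,A_i)$,
$i=1,2$. Both are non-degenerate, and
\begin{equation}\label{wells}
0<A_1<A_2,\qquad r_1<r_2,\qquad M_1<M_2,\qquad\text{where}\quad
r_i=\frac{\alpha^2}{m_i^2},\quad M_i=m_i+\frac{A_i^2}2 .
\end{equation}
The left and right derivatives of $2F$ at $t_c(h)$ are $M_2$ and $M_1$.

Finally, let $\rho(m)$ be the point of $[r_-,r_+]$ closest to
$\alpha^2/m^2$, and let
\[
s(m)=\alpha\sqrt{\rho(m)}-\tfrac12\rho(m)\,m,\qquad m\ge0 .
\]
This equals $\alpha^2/(2m)$ when $\alpha^2/m^2\in[r_-,r_+]$. For smaller
$m$ it is at least $\frac\alpha2\sqrt{r_+}$, and for larger $m$ it is at
least $-r_-m/2$. For parameters in a given compact set we can therefore
fix $r_-$ small and $r_+$ large so that replacing $\alpha^2/(2m)$ by
$s(m)$ changes neither the minimizers of $\Psi$ nor its values near
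them.

\section{The free energy as $T\to0$}\label{s:limit}

We begin with a lower bound for the Gaussian free energy with a variable
mass. Its remainder will supply the surface tension in
Sec.~\ref{s:true}.

\begin{lemma}\label{l:GT}
For every mass $r$,
\[
\sigma[r]\ge\int\sigma_\eta(r(x))\,dx
+c\,\eta^3\iint_{|x-y|\le10/\eta}|r(x)-r(y)|^2\,dx\,dy .
\]
\end{lemma}

\begin{proof}
Let $a=e^{-\tau\Omega/2}$, extended by zero on constants, and
$b=e^{-\tau r/2}$. The Golden-Thompson inequality in its dyadic form
\cite{Gol} gives
\[
\Tr e^{-\tau(\Omega+r)}\le\Tr(ab)^2
=\Tr a^2b^2-\tfrac12\|[a,b]\|_{HS}^2 .
\]
Insert this in
$\sigma[r]=\alpha|\TT|+\frac1{2\eta}\int_0^\infty
\Tr(e^{-\tau(\Omega+1)}-e^{-\tau(\Omega+r)})\,d\tau/\tau$.
The term $\Tr a^2b^2$ produces $\int\sigma_\eta(r)$. In terms of the
Fourier coefficients $b_p$ of $b$,
\[
\|[a,b]\|_{HS}^2=\sum_p|b_p|^2\sum_k|a(k+p)-a(k)|^2 .
\]
Let $1\le\tau\le2$. There are at least $c\eta|\TT|$ frequencies $k$ with
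$\eta\le|k|-1\le2\eta$ and $k\cdot p\ge\frac12|k||p|$. For these,
$a(k)-a(k+p)\ge c\min(1,|p|/\eta)$. Plancherel's theorem concludes the
proof.
\end{proof}

The next result is the conditional central limit theorem.

\begin{proposition}\label{p:clt}
Let $S$ be a non-empty union of cells, and let $\varphi=\Phi_r+Y$ have
law $\nu$, where $\int_{S_1}e[Y]\le C|S|$. Let $\iota$ assign to each
cell of $S$ a label in $\{1,2\}$, depending measurably on $\varphi$. On
an extended probability space there are a $\sigma$-field $\cY$ and
$\cY$-measurable functions $v$ on $\TT$ and $m\ge0$ on $S$, with $m$
constant on boxes, such that the following holds.
\begin{enumerate}[(i)]
\item $\E\int_S|v-\E[\varphi|\cY']|^2=o(|S|)$ for some
$\sigma$-field $\cY'\subset\cY$ that determines $\iota$.
\item Let $x$ be uniform in $S$. Along subsequences,
$(\varphi(x),v(x+\cdot),m(x),x_1\bmod2\pi)$ converges in law to
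\[
\big(v(0)+\sqrt m\,\mathsf n,\ v,\ m,\ \theta\big).
\]
Here $(v,\theta)$ is a wave field conditionally on $m$, and $\mathsf n$
is an independent standard normal variable. The variables
$\varphi(x)^2$, $v(x)^2$ and $m(x)$ are uniformly integrable.
\item Let $\hat r$ be a $\cY$-measurable mass that is constant on the
boxes of $S$ and deterministic outside $S$. Then
\[
\cF(\nu)\ge\E\Big[\sigma[\hat r]-\frac12\int_S\hat r\,m
+\int V(\varphi)\Big]
-\frac12\int_{\TT\setminus S}\hat r\operatorname{Var}\varphi
+\mathcal R-o(|S|).
\]
Here, with $\nu_\cY$ the conditional law of $\varphi$ and $\bar v$ its
mean,
\[
\mathcal R=\E\Big[\frac1\eta\Ent(\nu_\cY|\bar v+\gamma_{\hat r})
+\frac12\int_S\hat r(\bar v-v)^2\Big]\ge0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: restriction to a shell.} Fix a large integer $K$. Let $P$
be the Fourier projection onto $\Sigma=\{||k|-1|\le K\eta\}$. Let $\psi$
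be a cutoff equal to $1$ on $S$ and supported well inside $S_1$, and put
$X=P(\psi\varphi)$. Then
\begin{equation}\label{shell}
\E\|X\|^2\le C|S|,\qquad \E\|X-\psi\varphi\|^2\le C|S|/K .
\end{equation}
Indeed, $\E\|\cD(\psi Y)\|^2\le C|S|$, and $|\cD|\ge K$ off $\Sigma$. The
covariance of $\Phi_r$ is at most $C\eta^{-1}(\Omega+1)^{-1}$, whose
spectral mass outside the shell of half the width is at most $C/K$.
Finally, the frequencies $|p|>K\eta/2$ of $\psi$ have squared norm at
most $C|S|/K^2$.

\emph{Step 2: observations.} Let $\pi_\Sigma$ be the uniform probability
on the frequencies in $\Sigma$. Let $G_1,G_2,\dots$ be stationary
centered Gaussian fields with spectral measure $\pi_\Sigma$, independent
of each other and of $\varphi$. Let $\Pi$ denote averaging over boxes.
Starting from $\cY_0=\sigma(\iota)$, define
\[
v_n=\E[X|\cY_n],\qquad
\cY_{n+1}=\cY_n\vee\sigma\big(m_n,\ X+K^2G_{n+1}\big),
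\]
where $m_n$ is $\Pi((X-v_n)^2)$ on $S$, rounded down to a multiple of
$\eta$.

The entropy of $\iota$ is $O(\eta^3|S|)$. By \eqref{shell}, that of
$m_n$ is $O(\eta^{3/2}|\log\eta||S|)$. The squared Cameron-Martin norm of
$X$ relative to $G_n$ is at most $CK\eta\|X\|^2$. Hence each noisy
observation carries information at most $CK^{-3}\eta|S|$ about
$\varphi$. The mutual information thus satisfies
\begin{equation}\label{info}
I(\varphi;\cY_K)\le\big(CK^{-2}+o(1)\big)\eta|S| .
\end{equation}
Martingale increments are orthogonal, so there is $n<K$ with
$\E\|v_{n+1}-v_n\|^2\le C|S|/K$. We set $v=v_n$, $m=m_n$, $\cY'=\cY_n$,
$\cY=\cY_n\vee\sigma(m_n)$, $w=X-v$ and $G=G_{n+1}$.

\emph{Step 3: Stein's identity.} Let $\tau\in\R$, and let $\zeta$ be a
$\cY$-measurable function supported in $S$ with $|\zeta|\le1$. We claim
that
\begin{equation}\label{stein}
\Big|\E\int\zeta e^{i\tau w}(w-i\tau m)\Big|
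\le\big(C_\tau K^{-1/2}+o(1)\big)|S| .
\end{equation}
Put $a=\zeta e^{i\tau w}$ and $\mathsf e=e^{i\tau K^2G+\tau^2K^4/2}$, and
define
\[
H_0=P[a-i\tau(\Pi a)w],\qquad
H_1=P\big[a\mathsf e-i\tau\,\Pi(a\mathsf e)\,(w+K^2G)\big].
\]
Since $Pw=w$, the integral in \eqref{stein} equals $\int wH_0$, up to the
rounding error. Also $\E\|H_0\|^2\le C_\tau|S|$. The function $H_1$ is
$\cY_{n+1}$-measurable, so $\E\int wH_1=\E\int(v_{n+1}-v_n)H_1$. It
therefore suffices to show that $\E\|H_1-H_0\|^2=o(|S|)$ for fixed $K$.
We have
\[
H_1-H_0=P\big[a(\mathsf e-1-i\tau K^2G)\big]
+i\tau K^2P\big[(a-\Pi a)G\big]
-i\tau P\big[\Pi(a(\mathsf e-1))(w+K^2G)\big].
\]
Note that $G$ is independent of $(a,w)$. Computing the volume of the
intersection of two shells gives
\begin{equation}\label{curv}
\pi_\Sigma(\Sigma+p)\le CK\eta/|p| .
\end{equation}

By the Hermite expansion, the spectral measure of
$\mathsf e-1-i\tau K^2G$ is a summable combination of the convolution
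powers $\pi_\Sigma^{*l}$ with $l\ge2$. By \eqref{curv},
$\sup_p\pi_\Sigma^{*l}(\Sigma+p)\to0$ uniformly in $l\ge2$. So the first
term has mean square norm $o(|S|)$.

The function $a-\Pi a$ has mean zero on each box. By Poincar\'e's
inequality, its frequencies $|p|\le\eta^{3/4}$ have squared norm at most
$C\eta^{1/2}|S|$. On the other frequencies \eqref{curv} is $o(1)$. This
handles the second term.

The covariance of $G$ is $\sin|x|/|x|+o(1)$ for $|x|\le C\eta^{-1/2}$.
Hence, conditionally on $(a,w)$, the function $\Pi(a(\mathsf e-1))$
tends to zero in mean square, uniformly in $x$. It is bounded and
supported in $S$. This handles the third term and proves \eqref{stein}.

\emph{Step 4: conclusion.} Let $K\to\infty$ slowly. Then (i) follows from
\eqref{shell}. Since $\E\int_SU_\eta(\varphi)\le C|S|$, the variables
$\varphi(x)^2$ are uniformly integrable. By (i) and Jensen's inequality,
so are $v(x)^2$ and $m(x)$.

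The spectrum of $v$ lies in $\Sigma$. Hence $v(x+\cdot)$ is tight in
$C^\infty_{\rm loc}$, and its limits solve $\Delta v+v=0$. The sides of
the boxes diverge, so the limit is stationary and $m$ is invariant under
translations. Take for $\zeta(x)$ a bounded continuous function of
$(v(x+\cdot),m(x),x_1\bmod 2\pi)$. Then \eqref{stein} shows that the
conditional characteristic function $\phi$ of the limit of $w(x)$
satisfies $\phi'(\tau)=-\tau m\phi(\tau)$. So this limit is normal with
variance $m$. Fatou's lemma gives finite fourth moments, and (ii)
follows.

Finally, $\E\cF(\nu_\cY)=\cF(\nu)+\eta^{-1}I(\varphi;\cY)$, and the last
term is $o(|S|)$ by \eqref{info}. Apply \eqref{cF2} to $\nu_\cY$ with the
mass $\hat r$. Outside $S$ we have
$\E(\varphi-\bar v)^2\le\operatorname{Var}\varphi$. Inside $S$,
\[
\E\int_S\hat r\big((\varphi-\bar v)^2+(\bar v-v)^2\big)
=\E\int_S\hat r(\varphi-v)^2=\E\int_S\hat r\,m+o(|S|).
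\]
This proves (iii).
\end{proof}

The proof shows that one may adjoin to $m$ in (ii) the label $\iota(x)$
and any deterministic labeling of the cells by finitely many values. For
the limit in (ii), the expectation of $V$ conditionally on $m$ is
\begin{equation}\label{wick}
\frac t2m+\frac34m^2+\E\Big[\frac{t+3m}2v^2+gv^3+\frac14v^4-hv\cos\theta
\Bigm|m\Big],
\end{equation}
since a wave field has mean zero.

\begin{proof}[Proof of Theorem \ref{t:limit}]
For the upper bound, take a wave field and a constant mass $r$. Let
$\psi$ be a cutoff supported well inside the cube $(0,L)^3$ and equal to
$1$ at distance greater than $1/\eta$ from its boundary. Put
$y=\cC_\psi\big(v(\cdot-\theta e_1)\big)$. Use $y+\gamma_r$ as a trial
law in \eqref{gibbs}, and average over $(v,\theta)$. The boundary layer
has volume $o(|\TT|)$ and bounded mean energy density. By \eqref{cF2} and
\eqref{sigma}, $\limsup f$ is at most $\alpha^2/(2m)$ plus \eqref{wick},
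with $m=\alpha/\sqrt r$. Optimizing gives $\limsup f\le F$.

For the lower bound, represent $\mu$ as the law of $\Phi_1+Y$ with
equality in Lemma \ref{l:drift}. By \eqref{growth} and the upper bound,
$\int e[Y]\le C|\TT|$. Apply Proposition \ref{p:clt} with $S=\TT$ and
$\hat r=\rho(m)$. By Lemma \ref{l:GT},
\[
f\ge\E\fint\big(s(m)+V(\varphi)\big)-o(1).
\]
By Proposition \ref{p:clt}(ii), Fatou's lemma and \eqref{wick}, the lower
limit of the right-hand side is at least
\[
\E\Big[s(m)+\frac t2m+\frac34m^2+\mathcal L(t+3m,g,h)\Big]\ge F .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:braz}]
The function $f$ is concave in $t$, and
$2\partial_tf=\E\fint\varphi^2$. So (i) follows from Theorem
\ref{t:limit} and Proposition \ref{p:F}.

Equality must hold throughout the lower bound just proved. Hence in every
limit $m=\alpha/\sqrt{r(t)}$ almost surely, and $v$ minimizes
\eqref{Landau} with $a=t+3m$. Proposition \ref{p:landau} then gives
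(iii).

Now use Proposition \ref{p:clt}(iii) with the constant mass
$\hat r=r(t)$. The terms other than $\mathcal R$ add up to at least
$(F-o(1))|\TT|$, so $\mathcal R=o(|\TT|)$. Talagrand's inequality
\cite{Tal} states that the squared quadratic transport distance from a
law to a Gaussian measure is at most twice their relative entropy times
the norm of the covariance. That norm is at most $1/(\eta r(t))$ here.
So, conditionally on $\cY$, we can couple $\varphi-\bar v$ to a field
$\Phi$ of law $\gamma_{r(t)}$ with
$\E\|\varphi-v-\Phi\|^2\le C\mathcal R$. This field is independent of
$\cY$, which proves (ii).
\end{proof}

\section{The free energy at fixed $T$}\label{s:true}

In this section $g=0$, $h\in(0,h_0]$ is fixed, and $t\to t_c(h)$. With
the notation of \eqref{wells}, put $v_i=A_i\cos x_1$ and
$f_i=\cF(v_i+\gamma_{r_i})/|\TT|$. The numbers $f_1$, $f_2$ and $f$ all
tend to $F_*=F(t_c(h),0,h)$.

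We give a cell $Q$ the label $\iota=2$ if
$2\fint_Q\varphi\cos x_1>\frac12(A_1+A_2)$, and $\iota=1$ otherwise. In
the situation of Proposition \ref{p:clt}, we take $\hat r=\rho(m)$ on
$S$ and define
\[
\cH=\E\int_S\big(s(m)+V(\varphi)-F_*\big),\qquad
\Theta=\eta^3\,\E\iint_{\substack{x,y\in S\\|x-y|\le10/\eta}}
|\hat r(x)-\hat r(y)|^2 .
\]

\begin{lemma}\label{l:labels}
We have $\cH\ge-o(|S|)$ and
$\E\int_S|\hat r-r_\iota|^2\le C(\cH+\Theta)+o(|S|)$.
\end{lemma}

\begin{proof}
Consider an ergodic component of a limit in Proposition \ref{p:clt}(ii).
Let $\mathsf h$ be the mean of $s(m)+V-F_*$ on it. We use \eqref{wick},
Lemma \ref{l:waves}, \eqref{pin} and the non-degeneracy of the minima of
\eqref{Psi2}. Since $h>0$, they give
\begin{equation}\label{coer}
\mathsf h\ge c\min_{i}\big(|m-m_i|^2+\E(v-A_i\cos\theta)^2\big).
\end{equation}
Let $A(\cdot)$ be the affine function with $A(r_i)=A_i$. By Fatou's lemma
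and uniform integrability,
\[
\E\int_S\big(\dist(\hat r,\{r_1,r_2\})^2+|v-A(\hat r)\cos x_1|^2\big)
\le C\cH+o(|S|).
\]
Let $r_Q$ be the mean of $\hat r$ on a cell $Q$, and let
$a_Q=2\fint_Q\E[\varphi|\cY']\cos x_1$. By the last bound and Proposition
\ref{p:clt}(i), each of the functions
\[
\hat r-r_Q,\qquad \dist(r_Q,\{r_1,r_2\}),\qquad a_Q-A(r_Q)
\]
has mean square norm at most $C(\cH+\Theta)+o(|S|)$ on $S$. Since $\cY'$
determines the labels, $a_Q$ lies on the side of $\frac12(A_1+A_2)$
prescribed by $\iota$. Hence $|\hat r-r_\iota|$ is bounded by a multiple
of the sum of the absolute values of these three functions.
\end{proof}

Let now $\lambda$ be a deterministic labeling of all the cells. Its
\emph{interface} $\Gamma$ is the union of the cells that share a face
with a cell of the other label. Let $r_\lambda(x)=r_{\lambda(x)}$. Let
$v_\lambda=v_1+\cC_\psi(v_2-v_1)$, where $\psi$ is the indicator function
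of $\{\lambda=2\}$ mollified at scale $1/(2\eta)$. Then $v_\lambda$ and
$q_1(v_\lambda)$ are bounded, and $v_\lambda(x)=v_{\lambda(x)}(x)$ outside
$\Gamma_1$. For a drift $Z$ define
\[
\mathcal X(Z)=\cJ_{r_\lambda}(v_\lambda+Z)-\int f_{\lambda(x)}\,dx
=\mathcal X(0)+\int j_\lambda[Z].
\]
Here $j_\lambda[Z]$ is the difference of the integrands of
$\cJ_{r_\lambda}(v_\lambda+Z)$ and $\cJ_{r_\lambda}(v_\lambda)$. It
vanishes outside the support of $Z$. By Lemmas \ref{l:GT} and
\ref{l:local} and by \eqref{growth},
\begin{equation}\label{crude}
\mathcal X(0)\ge-C|\Gamma|,\qquad j_\lambda[Z]\ge c\,e[Z]-C .
\end{equation}

At points of label $i$ outside $\Gamma_1$ we have
$j_\lambda[Z]=j_i[Z,\Phi_{r_\lambda}]$, where
\begin{align*}
j_i[Z,\Phi]&=\E[N_i(\Phi)Z]+k_i[Z,\Phi],\qquad
N_i(\Phi)=V'(v_i+\Phi)-r_i\Phi,\\
k_i[Z,\Phi]&=\E\Big[\frac12\int_0^1q_{r_i}(\dot Z_s)\,ds
+b(v_i+\Phi,Z)+\frac{t-r_i}2Z^2\Big],
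\end{align*}
and $b(y,z)=U_\eta(y+z)-U_\eta(y)-U_\eta'(y)z$. Taylor's formula gives
$b(y,z)\ge cU_\eta(z)$.

\begin{lemma}\label{l:j}
Let $e=e[Z]$. Let $\Phi,\tilde\Phi$ be jointly Gaussian centered fields of
bounded variance, and put $\omega=(\E|\Phi-\tilde\Phi|^2)^{1/2}$. Then,
pointwise,
\begin{align*}
|k_i[Z,\Phi]|&\le C(e+e^{3/4}),&
|k_i[Z,\Phi]-k_i[Z,\tilde\Phi]|&\le C\omega e^{3/4},\\
|\E N_i(\Phi)Z|&\le Ce^{1/2},&
|\E(N_i(\Phi)-N_i(\tilde\Phi))Z|&\le C\omega(\E Z^2)^{1/2}.
\end{align*}
If $\Phi$ has law $\gamma_{r_i}$, then for every cell $Q$
\begin{equation}\label{lin}
\Big|\int_Q\E[N_i(\Phi)Z]\Big|\le o(1)\int_Q(1+e).
\end{equation}
\end{lemma}

\begin{proof}
We have $b(0,z)=U_\eta(z)$ and
\[
|\partial_yb(y,z)|\le C\min\big(z^2(|y|+|z|),\,\eta^{-2}|z|\big)
\le C(1+|y|)\big(z^2+U_\eta(z)\big)^{3/4}.
\]
The pointwise bounds follow from H\"older's inequality.

Since $(m_i,A_i)$ is a critical point of \eqref{Psi2}, we have, up to
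$o(1)$ in mean square,
\[
N_i(\Phi)=\tfrac14A_i^3\cos3x_1+\tfrac32A_i^2\,\Phi\cos2x_1
+3v_i(\Phi^2-m_i)+(\Phi^3-3m_i\Phi).
\]
The limiting spectral measure of each term gives no mass to the unit
sphere. Let $\psi$ be supported inside $Q$, vary on the scale
$\eta^{-1/2}$, and equal $1$ on all but a fraction $o(1)$ of $Q$. Let $P$
project onto $\{||k|-1|\le\eta^{1/4}\}$. Then
$\E\|P(\psi N_i(\Phi))\|^2=o(|Q|)$. On the other hand,
$\E\|(\Delta+1)(\psi Z)\|^2\le C\eta\int_Qe$, so that
$\E\|(1-P)(\psi Z)\|^2\le C\eta^{1/2}\int_Qe$. These two bounds give
\eqref{lin}.
\end{proof}

We next bound the cost of an interface, with an error proportional to
the volume of a neighborhood of it.

\begin{proposition}\label{p:contour}
There is $R_0$ with the following property. Let $S\supset\Gamma_{R_0}$ be
a union of cells, let $Z$ be a drift supported in $S$, and let $\iota$ be
the labels of $\varphi=\Phi_{r_\lambda}+v_\lambda+Z$. Then
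\[
\mathcal X(Z)\ge c_1\Big(|\Gamma|+\int e[Z]\Big)
-C\,\E|S\cap\{\iota\ne\lambda\}|-o(|S|),
\]
with $c_1>0$.
\end{proposition}

\begin{proof}
If $\int e[Z]$ exceeds a large multiple of $|S|$, this follows from
\eqref{crude}. Otherwise we apply Proposition \ref{p:clt}, with
$\hat r=\rho(m)$ on $S$ and $\hat r=r_\lambda$ elsewhere. Outside $S$ the
field is $v_\lambda+\Phi_{r_\lambda}$. By Lemma \ref{l:local}, the mean of
\[
\sigma_\eta(r_\lambda)-\tfrac12r_\lambda\operatorname{Var}\varphi
+\E V(\varphi)
\]
over a cell outside $S$, lying $d$ steps from $\Gamma$, is
$f_\lambda+O(d^{-5})$. Lemmas \ref{l:drift} and \ref{l:GT} therefore give
\[
\mathcal X(Z)\ge\cH+c\Theta-CR_0^{-1}|\Gamma|-o(|S|).
\]
Put $\Lambda=\E\int_S|\hat r-r_\lambda|^2$ and
$\mathsf d=\E|S\cap\{\iota\ne\lambda\}|$. By Lemma \ref{l:labels},
$\Lambda\le C(\cH+\Theta+\mathsf d)+o(|S|)$. The mass $r_\lambda$ jumps
across the interface, so $|\Gamma|\le C(\Theta+\Lambda)$. For $R_0$ large
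we conclude that
\begin{equation}\label{first}
|\Gamma|+|\cH|+\Lambda\le C(\mathcal X(Z)+\mathsf d)+o(|S|).
\end{equation}

It remains to bound $\int e[Z]$. Outside $\Gamma_1$ we can write
$j_\lambda[Z]=\frac12\E\int_0^1q_{r_\lambda}(\dot Z_s)\,ds+\mathsf j$,
where
\[
\mathsf j=\E\Big[V(\varphi)-\frac{r_\lambda}2(\varphi-v_\lambda)^2\Big]
-\E\Big[V(v_\lambda+\Phi_{r_\lambda})
-\frac{r_\lambda}2\Phi_{r_\lambda}^2\Big].
\]
Consider an ergodic component of a limit on which $\lambda=i$. Put
$m'=m-m_i$ and $v'=v-v_i$, where $v_i$ now stands for $A_i\cos\theta$. By
\eqref{wick} and the criticality of $(m_i,A_i)$, the terms of
$\mathsf j$ that are linear in $(m',v')$ reduce to
$\frac14A_i^3\E[v'\cos3\theta]=0$. The remaining terms are
\[
\tfrac34m'^2+\E\Big[\tfrac12(t+3m-r_i)v'^2+3m'v_iv'
+\tfrac14\big(v^4-v_i^4-4v_i^3v'\big)\Big]\ge-C(m'^2+\E v'^2).
\]
By \eqref{coer}, this is at least $-C(\mathsf h+|\rho(m)-r_i|^2)$.
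Applying Fatou's lemma to the combined integrand, and Lemma
\ref{l:local} to the second expectation in $\mathsf j$, we get
\[
\int_{S\setminus\Gamma_1}\mathsf j\ge-C(\cH+\Lambda+|\Gamma|)-o(|S|).
\]
In view of \eqref{crude} and \eqref{first}, the quantity
$\E\int\!\int_0^1q_1(\dot Z_s)\,ds$ is bounded by the right-hand side of
\eqref{first}, with a larger constant. So is $\E\|Z\|^2$. Finally,
$b\ge cU_\eta$ and Lemmas \ref{l:j} and \ref{l:local} give
\[
c\,\E\int U_\eta(Z)\le\int j_\lambda[Z]+C\,\E\|Z\|^2+C|\Gamma|+o(|S|).
\]
This completes the proof.
\end{proof}

Away from the interface an error $o(1)$ per unit volume is too large.
The following covering argument avoids it, by comparing with the exact
free energy $f$. From now on $\vartheta\in(0,\frac14)$ is fixed.

\begin{lemma}\label{l:leaves}
Let $D$ be a union of cells with $|D|\ge\frac\vartheta4|\TT|$. Let $Z$ be
a drift supported at distance greater than $2$ from $\TT\setminus D$,
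with $\int e[Z]\le\varsigma^2|\TT|$ for some $\varsigma\in(0,1]$. Assume
that the noise outside $D$ is independent of the pair formed by $Z$ and
the noise in $D$. Then
\[
\int j_i[Z,\Phi_{r_i}]\ge(f-f_i)|D|-C_\vartheta\,\varsigma\,|D_1\setminus D| .
\]
\end{lemma}

\begin{proof}
Let $y_1,y_2,\dots$ be independent and uniform in $2\pi\Z^3/L\Z^3$. Put
\[
O^l=\bigcup_{n<l}(D+y_n),\qquad S^l=(D+y_l)\setminus O^l .
\]
Almost surely, finitely many of the sets $S^l$ partition $\TT$. Fix the
translations, and let $(B^l,Z^l)$ be independent copies of $(B,Z)$,
translated by $y_l$. Let $\psi_l$ be a cutoff that vanishes within
distance $1/(2\eta)$ of $O^l$ and equals $1$ beyond distance $1/\eta$.
Then
\[
\tilde B=\sum_l1_{S^l}B^l,\qquad \tilde Z=\sum_l\cC_{\psi_l}Z^l
\]
are a noise and a drift for the joint filtration. The $l$-th term of
$\tilde Z$ is supported in $S^l$. By \eqref{gibbs} and Lemma
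\ref{l:drift},
\begin{equation}\label{cover}
(f-f_i)|\TT|\le\int j_i\big[\tilde Z,\Phi_{r_i}[\tilde B]\big].
\end{equation}

By the independence assumption, the law of $(\tilde B,Z^l)$ is that of
$(B^l,Z^l)$ with the noise replaced on $O^l$ by an independent one. In
particular, no error arises at the boundary of $D+y_l$ itself. Lemmas
\ref{l:local}, \ref{l:cut} and \ref{l:j} show that the integrals of
$j_i[\tilde Z,\Phi_{r_i}[\tilde B]]$ and of $j_i[Z^l,\Phi_{r_i}[B^l]]$
over $S^l$ differ by at most
\begin{equation}\label{leaferr}
C\int_{\TT\setminus O^l}\big(1+\eta\dist(x,O^l)\big)^{-5}
\big(\varsigma+\varsigma^{-1}e[Z^l]\big)\,dx .
\end{equation}

Now average over the translations, and put $p=|D|/|\TT|$. A given point
lies outside $O^l$ with probability $(1-p)^{l-1}$, and $y_l$ is
independent of $O^l$. Hence the main terms add up to
$p^{-1}\int j_i[Z,\Phi_{r_i}]$. Bound the weight in \eqref{leaferr} by the
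sum of the corresponding weights of the sets $D+y_n$, $n<l$. Its average
at any point is then at most
$C(l-1)(1-p)^{l-2}|D_1\setminus D|/|\TT|$. So the errors add up to at
most $Cp^{-2}\varsigma|D_1\setminus D|$. Multiplying \eqref{cover} by $p$
proves the lemma.
\end{proof}

We can now prove the main technical result of this section.

\begin{theorem}[Peierls bound]\label{t:peierls}
There are $c_0>0$, $\delta\in(0,\vartheta/2)$ and an integer $R_1$ such
that the following holds for $\eta$, $(\eta L)^{-1}$ and $|t-t_c(h)|$
small. Let $\lambda$ be a labeling in which each label occupies a volume
of at least $\frac\vartheta2|\TT|$. Let $\cA_\lambda$ be the event that
$\iota=\lambda$ on $\Gamma_{2R_1}$ and
$|\{\iota\ne\lambda\}|\le\delta|\TT|$. Then
\[
\mu(\cA_\lambda)\le e^{-c_0\eta|\Gamma|}.
\]
\end{theorem}

\begin{proof}
We shall choose a large integer $M\ge R_0$, then $R_1$, and then
$\delta$. Suppose that the bound fails. By Lemma \ref{l:drift}, represent
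$\mu(\cdot|\cA_\lambda)$ as the law of $\Phi_{r_\lambda}+v_\lambda+Z$, with
equality. Write $e=e[Z]$. By \eqref{gibbs},
\begin{equation}\label{contra}
\mathcal X(Z)+\int(f_\lambda-f)<c_0|\Gamma| .
\end{equation}
If $c_0\le c_1/2$, Proposition \ref{p:contour} with $S=\TT$ yields
\begin{equation}\label{small}
|\Gamma|+\int e\le C\delta|\TT| .
\end{equation}

\emph{Step 1: where to cut.} Let $E(R)=|\Gamma|+\int_{\Gamma_R}e$. Choose
$R\in\{M,2M,4M,\dots\}$ maximizing $R^{-10}E(R)$, and put $E=E(R)$. Then
\begin{equation}\label{max}
E\ge(R/M)^{10}|\Gamma|,\qquad E(2^kR)\le2^{10k}E\quad(k\ge0).
\end{equation}
Let $n(x)$ be the number of steps from the cell of $x$ to $\Gamma$, and
let $w_d(x)=(1+|n(x)-d|)^{-30}$. The mean of $w_d$ over the integers
$d\in(R,2R]$ is at most $CR^{-1}(1+n/R)^{-20}$. Also
$|\Gamma_k|\le Ck^3|\Gamma|$. By \eqref{max}, we can therefore fix such a
$d$ with
\begin{equation}\label{slab}
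\int w_d\,e\le CE/R,\qquad\int w_d\le CR^2|\Gamma| .
\end{equation}
Note that $|\Gamma_d|\le CM^3E$. By \eqref{small}, the sets
$D^i=\{\lambda=i\}\setminus\Gamma_d$ have volume at least
$\frac\vartheta4|\TT|$ if $\delta$ is small.

\emph{Step 2: the cost of cutting.} By Lemma \ref{l:cut}, we obtain
drifts $Z^0,Z^1,Z^2$ supported well inside $\Gamma_d,D^1,D^2$,
respectively. On these sets they agree with $Z$, except in the two
layers $\Gamma_{d+1}\setminus\Gamma_{d-1}$. Let
$\tilde\Phi^i=\Phi_{r_i}[\tilde B^i]$, where $\tilde B^i$ is the original
noise on $D^i$ and an independent noise elsewhere. We claim that
\begin{equation}\label{cutcost}
\Big|\mathcal X(Z)-\mathcal X(Z^0)
-\sum_{i=1,2}\int j_i[Z^i,\tilde\Phi^i]\Big|
\le C\big(M^{-1/4}+M^2o(1)\big)E .
\end{equation}

The integrands agree on $\Gamma_{d-1}$. Outside this set, we first
replace $\Phi_{r_\lambda}$ by $\Phi_{r_i}$ at the points of label $i$. By
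Lemmas \ref{l:local} and \ref{l:j}, this costs at most
$CR^{-10}\int w_d(1+e)$. On each cell $Q$, the terms containing $N_i$
then differ by at most $\min(o(1),Cw_d^2)\int_Q(1+e)$. Here the first
bound is \eqref{lin}, and the second follows from Lemma \ref{l:local}.
Their total is $o(1)\int w_d(1+e)$. By Lemma \ref{l:j}, H\"older's
inequality and \eqref{slab}, the terms $k_i$ differ in total by at most
\[
C\int w_d\,e+C\Big(\int w_d\Big)^{1/4}\Big(\int w_d\,e\Big)^{3/4}
\le CR^{-1/4}E .
\]
Since $R^2|\Gamma|\le M^2E$, this proves \eqref{cutcost}.

\emph{Step 3: the three pieces.} If $R>R_1$, then \eqref{crude} and
\eqref{max} give
\[
\mathcal X(Z^0)\ge cE-CR^3|\Gamma|\ge(c-CM^{10}R_1^{-7})E .
\]
If $R\le R_1$, we apply Proposition \ref{p:contour} with $S=\Gamma_d$. On
$\Gamma_{d-1}$ the field is unchanged, so its labels equal $\lambda$. In
the last layer, the contribution of $\Phi_{r_\lambda}$ to
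$\fint_Q\varphi\cos x_1$ has variance $O(\eta^2)$. By Chebyshev's
inequality and \eqref{slab}, the expected volume with a wrong label is
at most $CE/R+o(|\Gamma_d|)$. In both cases, for $M$ and then $R_1$
large,
\[
\mathcal X(Z^0)\ge\big(c_2-M^3o(1)\big)E,
\]
where $c_2>0$ does not depend on $M$, $R_1$ or $\delta$.

By \eqref{small}, Lemma \ref{l:leaves} applies to the other two pieces
with $\varsigma=C\sqrt\delta$. It gives
\[
\int j_i[Z^i,\tilde\Phi^i]\ge(f-f_i)|D^i|-C_\vartheta\sqrt\delta\,M^3E .
\]
Finally, $\int_{\Gamma_d}|f_\lambda-f|\le M^3o(1)E$. Adding these
estimates, the bulk terms cancel exactly, and we obtain
\[
\mathcal X(Z)+\int(f_\lambda-f)\ge
\big(c_2-CM^{-1/4}-C_\vartheta\sqrt\delta\,M^3-M^3o(1)\big)E
\ge\frac{c_2}2|\Gamma| .
\]
This contradicts \eqref{contra} for $c_0=\frac12\min(c_1,c_2)$.
\end{proof}

Let $\mathfrak p=|\{\iota=2\}|/|\TT|$ be the volume fraction of the
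ordered phase.

\begin{corollary}\label{c:gap}
$\mu(\vartheta\le\mathfrak p\le1-\vartheta)\to0$.
\end{corollary}

\begin{proof}
We measure distances in steps, and let $N$ be the number of cells.
Consider the faces that separate cells with different labels $\iota$.
Link two such faces if their distance is at most $2R_1+3$, and call the
resulting components contours. Let $P_k$ be the total number of faces in
the contours of diameter at least $k$. For a small $\delta'>0$, let
$K\in\{1,2,\dots,\infty\}$ be the least $k$ with $P_k>\delta'e^{-k}N$.

The contours of diameter less than $K$ have diameter at most
$\log(N/\delta')+1$. So each of them bounds a set of cells within its
bounding box. Flipping the labels in each of these sets erases these
contours and defines a labeling $\lambda$. It differs from $\iota$ in at
most $\sum_{k<K}(k+1)P_k\le C\delta'N$ cells. We choose $\delta'$ so that
their volume is at most $\delta|\TT|$.

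The $(2R_1+3)$-neighborhood of a remaining contour is connected, meets no
erased contour, and is too large to lie inside one. So $\lambda=\iota$
there. If $\vartheta\le\mathfrak p\le1-\vartheta$, it follows that
$\lambda$ is admissible in Theorem \ref{t:peierls}, that $K<\infty$, and
that $\cA_\lambda$ occurs.

We count the labelings $\lambda$ that arise with given $K$ and $P=P_K$.
They have at most $J=CP/K$ contours, and $N<e^KP/\delta'$. One face of
each contour can be chosen in at most $(e+3eN/J)^J\le e^{CP}$ ways. The
contours can then be completed in at most $e^{CP}$ ways. Also $K\le CP$,
and $\eta|\Gamma|\ge c\eta^{-2}P$. By Theorem \ref{t:peierls}, the
probability in question is at most
$\sum_{P\ge1}e^{(C-c\eta^{-2})P}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:true}]
Let $\cA$ be an event with $\mu(\cA)\ge\frac13$. By \eqref{gibbs}, the law
$\mu(\cdot|\cA)$ has free energy $(F_*+o(1))|\TT|$. Proposition
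\ref{p:clt} with $S=\TT$ and Lemma \ref{l:GT} give
$\cH+c\Theta\le o(|\TT|)$. By Lemma \ref{l:labels} and \eqref{coer}, every
limit has $m=m_\iota$ and $v(0)=A_\iota\cos\theta$. Hence
\begin{equation}\label{lever}
\E\Big[\fint\varphi^2\Bigm|\cA\Big]
=M_1+(M_2-M_1)\,\E[\mathfrak p|\cA]+o(1).
\end{equation}

By Theorem \ref{t:limit} and concavity, we can choose $t_-<t_c(h)<t_+$,
tending slowly to $t_c(h)$, so that $\E\fint\varphi^2$ tends to $M_2$ at
$t_-$ and to $M_1$ at $t_+$. By \eqref{lever}, $\E\mathfrak p$ tends to
$1$ at $t_-$ and to $0$ at $t_+$. By continuity, there is
$t_L\in(t_-,t_+)$ at which the events $\cA_1=\{\mathfrak p<\vartheta\}$
and $\cA_2=\{\mathfrak p>1-\vartheta\}$ have the same probability. By
Corollary \ref{c:gap}, this probability tends to $\frac12$.

Thus, for every sufficiently small $\eta$ and all large $L$, there is
$t_L$ within $\vartheta$ of $t_c(h)$ at which $\mu(\cA_i)\ge\frac13$ and
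the numbers $M_i^L=\E[\fint\varphi^2|\cA_i]$ satisfy
$|M_i^L-M_i|\le C\vartheta$. Using these two conditioned measures as
trial laws in \eqref{gibbs} gives, for all $t$ and $i=1,2$,
\[
f_{\eta,L}(t)\le f_{\eta,L}(t_L)+\frac{t-t_L}2M_i^L
+\frac{\log3}{\eta|\TT|}.
\]
Now keep $\eta$ fixed, and let $L\to\infty$ along a subsequence of the
given sequence for which $t_L\to t^*$ and the $M_i^L$ converge. Concave
functions converge locally uniformly. So $2f_\eta$ has at $t^*$ one
supergradient within $C\vartheta$ of $M_1$ and another within $C\vartheta$
of $M_2$. Since $\vartheta$ is arbitrary, this proves the bounds on the
one-sided derivatives. The behavior as $h\to0$ follows from the
construction in Sec.~\ref{s:limitF}.
\end{proof}

\end{document}
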